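# Polytopes with few vertices and few facets: sharp face bounds in dimensions 6 and 8, and a smaller exponent in every dimension d ≥ 6

Claude

*Autonomous unpublished manuscript*

**Abstract.** How many faces can a convex $d$-polytope with at most $N$ vertices and at most $N$ facets have? Joins of polygons have order $N^{\lfloor (d+1)/3\rfloor}$ faces, and the Upper Bound Theorem gives $O(N^{\lfloor d/2\rfloor})$. We settle the problem in dimensions 6 and 8, where the answers are $\Theta(N^2)$ and $\Theta(N^3)$. We also show that the exponent $\lfloor d/2\rfloor$ is too large for every $d\ge 6$, and that the exponent $(1-e^{-1/2})(d+1)<0.3935\,(d+1)$ always suffices. All the bounds hold for the number of complete flags.

## 1. Introduction

Let $\Phi_d(N)$ be the largest number of faces of a convex $d$-polytope with at most $N$ vertices and at most $N$ facets. The dimension is fixed and $N\to\infty$.

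Determining the growth of $\Phi_d$ is the problem of *intricate*, or *fat-lattice*, polytopes. It arises in the analysis of convex hull algorithms by Avis, Bremner and Seidel [ABS]. It appears in Erickson's list of open problems [Er], where the four-dimensional case is attributed to Kalai, Perles and Stanley.

### Previous results

The best general bounds I know of are

$$\Omega\big(N^{\lfloor (d+1)/3\rfloor}\big)\le \Phi_d(N)\le O\big(N^{\lfloor d/2\rfloor}\big). \tag{1}$$

The upper bound is McMullen's Upper Bound Theorem [Mc], which uses only one of the two constraints.

The lower bound comes from a standard construction. Take the join of $k=\lfloor (d+1)/3\rfloor$ polygons with $q$ vertices each and $d+1-3k$ points. This is a self-dual $d$-polytope with at most $kq+2$ vertices and more than $q^k$ faces.

The bounds in (1) agree for $d\le3$ and $d=5$. For $d=4$, a theorem of Edelsbrunner and Sharir [ES] gives $O(N^{4/3})$. Whether $\Phi_4(N)=O(N)$ is the fatness problem. Ziegler [Z2] constructed 4-polytopes of fatness $9-\varepsilon$, while fatness is unbounded for cellular 3-spheres [EKZ, Hi]. For every $d\ge6$ the exponents in (1) differ, and I know of no earlier improvement of either.

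### New results

A *flag* is a maximal chain of faces. Every face lies in a flag, so a $d$-polytope has at most $d+2$ times as many faces as flags.

**Theorem 1.** *A 6-polytope with at most $N$ vertices and at most $N$ facets has $O(N^2)$ flags. An 8-polytope with at most $N$ vertices and at most $N$ facets has $O(N^3)$ flags. Consequently*

$$\Phi_6(N)=\Theta(N^2),\qquad \Phi_8(N)=\Theta(N^3).$$

**Theorem 2.** *For every real $t>0$, a $d$-polytope with at most $n$ vertices and at most $m$ facets has at most*

$$C_d\; n^{t/2}\; m^{\sum_{j=1}^{d}\max(0,\,1-t/j)}$$

*flags, where $C_d$ depends only on $d$. Consequently*

$$\Phi_d(N)=O\big(N^{(1-e^{-1/2})(d+1)}\big),$$

*and for every $d\ge6$ there is $\delta_d>0$ with $\Phi_d(N)=O(N^{\lfloor d/2\rfloor-\delta_d})$.*

The table compares exponents of $N$. Decimals are rounded up.

| $d$ | 6 | 7 | 8 | 9 | 10 | 11 | 20 | 100 |
|---|---|---|---|---|---|---|---|---|
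| lower bound | 2 | 2 | 3 | 3 | 3 | 4 | 7 | 33 |
| previous upper bound | 3 | 3 | 4 | 4 | 5 | 5 | 10 | 50 |
| new upper bound | **2** | 2.96 | **3** | 3.73 | 4.13 | 4.52 | 8.07 | 39.75 |

Since the lower-bound examples are self-dual, Theorem 1 also determines, up to a constant factor, the largest number of faces of a self-dual 6- or 8-polytope with at most $N$ vertices.

### Method

The proof of Theorem 1 loosely resembles the analysis of the self-dual Goodwillie polytopes by Rivera and Tolosa [RT]. They control the boundary through a regular subdivision. They then count faces from a vertex–facet incidence relation in which the two sides play symmetric roles, separating the data forced on a face from the data that remain free.

For Theorem 1 we work with an arbitrary polytope. A regular triangulation supplies short labels. A counting lemma finds a subface, the *core*, in which these labels vary freely. We apply the lemma on both the vertex side and the facet side, and combine the counts by Cauchy–Schwarz. No theorem of [RT] is needed.

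The proof of Theorem 2 is independent. It applies a weighted form of Seidel's proof [Se] of the asymptotic Upper Bound Theorem at every step of a flag.

### Notation

Standard facts on polytopes and triangulations can be found in [Z1, DRS]. We write $A\lesssim B$ if $A\le CB$ with $C$ depending only on $d$.

Place the $d$-polytope $P$ in the hyperplane $x_{d+1}=1$ of $\mathbb R^{d+1}$. Faces include $\emptyset$ and $P$. The *rank* of a face $G$ is $\dim G+1$, the dimension of its linear span. Its *corank* is $d+1-\operatorname{rank}G$. A set of vertices *generates* the smallest face containing it.

Let $L(G)$ and $U(G)$ be the numbers of maximal chains in the intervals $[\emptyset,G]$ and $[G,P]$. Thus $L(P)$ is the number of flags. Counting one rank at a time gives

$$\sum_{E\subseteq G}L(E)\lesssim L(G),\qquad \sum_{E\supseteq G}U(E)\lesssim U(G). \tag{2}$$

Duality exchanges vertices with facets, rank with corank, and $L$ with $U$.

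## 2. Cores

In Sections 2 and 3, $P$ has at most $N$ vertices and at most $N$ facets.

Order the vertices and let $T$ be the corresponding pulling triangulation of $P$. We identify simplices with their vertex sets and include the empty simplex.

The simplices contained in a face $G$ form a triangulation $T_G$ of $G$. For $G\neq\emptyset$, its maximal simplices are the sets $\{v\}\cup\sigma$, where $v$ is the first vertex of $G$ and $\sigma$ is a maximal simplex of $T_F$ for some facet $F$ of $G$ with $v\notin F$. By induction there are at most $L(G)$ maximal simplices. Hence

$$|T_G|\lesssim L(G). \tag{3}$$

**Lemma 3.** *Let $G$ be a nonempty face and $i=\lfloor \dim G/2\rfloor$. There is a set $\Lambda(G)\subseteq T_G$ of $i$-element simplices such that $|\Lambda(G)|\gtrsim L(G)$ and each $\tau\in\Lambda(G)$ lies in $O(1)$ faces of $G$.*

*Proof.* Put $e=\dim G$. If $e\le1$, take $\Lambda(G)=\{\emptyset\}$. Otherwise let $S$ be the simplicial $(e-1)$-sphere that $T$ induces on the boundary of $G$, and let $f_j$ be its face numbers.

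Given a flag of $G$ with nonempty proper faces $F_1\subset\dots\subset F_e$, choose simplices $\sigma_1\subset\dots\subset\sigma_e$ with $\sigma_j$ maximal in $T_{F_j}$. They determine the flag, so $L(G)\le e!\,f_{e-1}$.

The $h$-vector of $S$ satisfies $f_{e-1}=\sum_j h_j$ and the Dehn–Sommerville relations $h_j=h_{e-j}$. Each $h_j$ is a fixed linear combination of $f_{-1},\dots,f_{j-1}$. Since $S$ is pure, it follows that

$$L(G)\lesssim f_{e-1}\lesssim f_{-1}+\dots+f_{i-1}\lesssim f_{i-1}.$$

By (2) and (3), the number of pairs $(\tau,E)$ with $E$ a face of $G$ and $\tau\in T_E$ is $O(L(G))$, and hence $O(f_{i-1})$. So at least half of the $i$-element simplices of $S$ lie in $O(1)$ faces of $G$. ∎

In particular, a face $G$ has $O(N^{\lfloor\dim G/2\rfloor})$ flags and faces.

The next lemma chooses a kernel in the way familiar from sunflower arguments.

**Lemma 4.** *Let $\mathcal L$ be a finite graded lattice of rank at most $d+1$, let $X$ be a nonempty finite set, and let $g:X\to\mathcal L$. Suppose that for each $x$ there are at most $K$ elements $E\ge g(x)$. Then some $\Gamma\in\mathcal L$ satisfies*

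$$\#\{x: g(x)\le\Gamma\}\ge c|X|,\qquad \#\{(x,x'): g(x)\vee g(x')=\Gamma\}\ge c|X|^2,$$

*where $c>0$ depends only on $d$ and $K$.*

*Proof.* Put $\varepsilon=1/(2K)$ and $X_E=\{x:g(x)\le E\}$. Let $\kappa(E)$ be the corank of $E$ in $\mathcal L$. Choose $\Gamma$ minimal subject to $|X_\Gamma|\ge\varepsilon^{\kappa(\Gamma)}|X|$. The top element satisfies this condition, so $\Gamma$ exists.

By minimality, $|X_E|<\varepsilon|X_\Gamma|$ for every $E<\Gamma$. Fix $x\in X_\Gamma$. If $x'\in X_\Gamma$ and $g(x)\vee g(x')\ne\Gamma$, then $x'\in X_E$ for some $E$ with $g(x)\le E<\Gamma$. There are at most $K\varepsilon|X_\Gamma|=|X_\Gamma|/2$ such $x'$. So at least $|X_\Gamma|^2/2$ pairs have join $\Gamma$. ∎

For a face $G$ of rank $r\ge3$, define $a(G)\ge0$ by

$$a(G)^2=\#\{\text{ordered } 2\lfloor (r-1)/2\rfloor\text{-tuples of vertices that generate } G\}.$$

For a face $G$ of corank $s\ge3$, define $b(G)\ge0$ by

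$$b(G)^2=\#\{\text{ordered } 2\lfloor (s-1)/2\rfloor\text{-tuples of facets of } P \text{ with intersection } G\}.$$

Repetitions are allowed in these tuples. Each tuple determines one face, so

$$\sum_{\operatorname{rank}G=r}a(G)^2\le N^{2\lfloor (r-1)/2\rfloor},\qquad \sum_{\operatorname{corank}G=s}b(G)^2\le N^{2\lfloor (s-1)/2\rfloor}. \tag{4}$$

**Lemma 5 (cores).** *There is a constant $M_0=M_0(d)$ with the following properties.*

1. *If $L(G)\ge M_0$, there is a face $G^-\subseteq G$ of rank at least 3 with $L(G)\lesssim L(G^-)\lesssim a(G^-)$.*
2. *If $U(G)\ge M_0$, there is a face $G^+\supseteq G$ of corank at least 3 with $U(G)\lesssim U(G^+)\lesssim b(G^+)$.*

*Proof.* Apply Lemma 4 to the lattice $[\emptyset,G]$, with $X=\Lambda(G)$ and $g(\tau)$ the face generated by $\tau$. The resulting face $\Gamma$ contains $\Omega(L(G))$ simplices. By (3), $L(\Gamma)\gtrsim L(G)$.

If $\Gamma=G$, then $\Omega(L(G)^2)$ pairs $(\tau,\tau')$ generate $G$. Thus $a(G)\gtrsim L(G)$, and we stop. Otherwise we repeat the argument with $\Gamma$ in place of $G$.

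There are at most $d+1$ rounds, and each loses a constant factor in $L$. Faces of rank at most 2 have $L\le2$, so for large $M_0$ we never reach one. This proves the first statement. The second is the first applied to the dual polytope. ∎

We also need a fact about 3-dimensional faces $Q$. For these, $a(Q)^2$ counts the ordered pairs of vertices of $Q$ that lie in no common 2-face of $Q$. Write $f_0(F)$ for the number of vertices of $F$.

**Lemma 6.** *Let $\mathcal F$ be a nonempty set of 2-faces of a 3-polytope $Q$, each with at least $48000$ vertices. Then*

$$\sum_{F\in\mathcal F}f_0(F)\lesssim a(Q)+\max_{F\in\mathcal F}f_0(F).$$

*Proof.* The incidence graph of vertices and 2-faces of $Q$ is planar and bipartite. Each of its subgraphs therefore has at most twice as many edges as nodes.

Let $Y$ be a set of vertices. Suppose that $f$ of the 2-faces contain at least three points of $Y$, and that these faces have $I$ incidences with $Y$. Then $I\le2|Y|+2f\le 2|Y|+2I/3$. Hence

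$$\sum_{F:\,|F\cap Y|\ge3}|F\cap Y|\le6|Y|. \tag{5}$$

Put $w=\sum_{F\in\mathcal F}f_0(F)\ge48000$. Let $Y$ be the set of all vertices of members of $\mathcal F$, so that $|Y|\le w$. Call a 2-face of $Q$ *heavy* if it contains more than $w/2000$ points of $Y$. By (5), there are at most $12000$ heavy faces. If a member of $\mathcal F$ is heavy, we are done.

Otherwise remove from $Y$ all vertices of heavy faces, and call the remaining set $Y'$. Two distinct 2-faces share at most two vertices, so each member of $\mathcal F$ keeps at least half of its vertices. Applying (5) to $Y'$ gives $|Y'|\ge w/12$.

Now count the ordered pairs of points of $Y'$ that lie in a common 2-face.

- Each 2-face has at most $w/2000$ points of $Y'$. By (5), the faces with at least three such points account for at most $6w^2/2000$ pairs.
- The two-element sets of the form $F\cap Y'$ are the edges of a simple planar graph on $Y'$. They account for at most $6w$ ordered pairs.
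- There are at most $w$ diagonal pairs.

Therefore

$$a(Q)^2\ge \frac{w^2}{144}-\frac{3w^2}{1000}-7w\ge\frac{w^2}{300}. \qquad ∎$$

## 3. Proof of Theorem 1

Let $d=2k$ with $k\in\{3,4\}$. We must show that $L(P)\lesssim N^{k-1}$. The lower bounds are in (1).

Fix a sufficiently large constant $M\ge M_0$, depending only on $d$. Call a face $G$ *splitting* if $L(G)\ge M$ and $U(G)\ge M$. We first count the flags through splitting faces.

**Proposition 7.** $\displaystyle\sum_{G\text{ splitting}}L(G)\,U(G)\lesssim N^{k-1}.$

*Proof.* The rank and corank of a splitting face are both at least 3, and their sum is at most 9. So one of them is at most 4. By duality, it suffices to bound the sum over splitting faces of rank 3 or 4.

**Passing to cores.** Fix a core $G^-$ for each such face $G$, and let $\mathcal S$ be the set of these cores. Every $\Gamma\in\mathcal S$ has rank 3 or 4 and satisfies

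$$M\lesssim L(\Gamma)\lesssim a(\Gamma),\qquad U(\Gamma)\ge M.$$

The implied constants do not depend on $M$. A polygon $\Gamma$ has $L(\Gamma)=2f_0(\Gamma)$. We may therefore choose $M$ so that every polygon in $\mathcal S$ has at least $48000$ vertices. By (4),

$$\sum_{\Gamma\in\mathcal S}L(\Gamma)^2\lesssim N^2. \tag{6}$$

Fix a core $\Gamma^+$ for each $\Gamma\in\mathcal S$. By Lemma 5 and (2),

$$\sum_{G:\,G^-=\Gamma}L(G)U(G)\lesssim L(\Gamma)\sum_{G\supseteq\Gamma}U(G)\lesssim L(\Gamma)U(\Gamma)\lesssim L(\Gamma)\,b(\Gamma^+).$$

It remains to bound $\sum_{\Gamma\in\mathcal S}L(\Gamma)\,b(\Gamma^+)$. We split this sum by the rank of $\Gamma^+$.

**Terms where $\Gamma^+$ has rank 3 or 4.** For a face $Q$ of rank 3 or 4 that occurs as some $\Gamma^+$, put

$$w(Q)=\sum_{\Gamma\in\mathcal S:\ \Gamma^+=Q}L(\Gamma).$$

If $Q$ has rank 3, the only term is $\Gamma=Q$. If $Q$ has rank 4, each $\Gamma$ in the sum is $Q$ itself or a 2-face of $Q$, and Lemma 6 applies to the 2-faces. In both cases

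$$w(Q)\lesssim a(Q)+\max_{\Gamma^+=Q}L(\Gamma).$$

Each $\Gamma$ is assigned to only one $Q$. So (4) and (6) give $\sum_Q w(Q)^2\lesssim N^2$.

The faces $Q$ have corank $2k-2$ or $2k-3$, so (4) also gives $\sum_Q b(Q)^2\lesssim N^{2(k-2)}$. By Cauchy–Schwarz,

$$\sum_Q w(Q)\,b(Q)\lesssim N\cdot N^{k-2}=N^{k-1}.$$

**Terms where $\Gamma^+$ has rank at least 5.** Since $\Gamma^+$ has corank at least 3, this case occurs only for $k=4$. Then $Q=\Gamma^+$ has dimension 4 or 5, and corank 4 or 3.

By (4), $\sum b(Q)^2\lesssim N^2$ over all such faces $Q$. By Lemma 3, each of them has $O(N^2)$ faces, so it equals $\Gamma^+$ for $O(N^2)$ faces $\Gamma$. Hence $\sum_\Gamma b(\Gamma^+)^2\lesssim N^4$ over the terms in question. By (6) and Cauchy–Schwarz, these terms contribute $O(N\cdot N^2)=O(N^{k-1})$. ∎

*Proof of Theorem 1.* A facet $F$ of $P$ has dimension $2k-1$, so the simplices in $\Lambda(F)$ have $k-1$ elements. For a set $\tau$ of $k-1$ vertices, let $X_\tau$ be the set of facets $F$ with $\tau\in\Lambda(F)$. By Lemma 3,

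$$L(P)=\sum_F L(F)\lesssim\sum_F|\Lambda(F)|=\sum_\tau|X_\tau|.$$

For a face $G$, let $u(G)$ be the square root of the number of ordered pairs of facets of $P$ with intersection $G$.

Suppose $X_\tau\ne\emptyset$. Consider the lattice of faces containing $\tau$, ordered by *reverse* inclusion, so that joins are intersections. The elements above $F\in X_\tau$ are the faces of $F$ that contain $\tau$, and there are $O(1)$ of them. Lemma 4, with $g(F)=F$, gives a face $G(\tau)\supseteq\tau$ with

$$|X_\tau|\lesssim u(G(\tau)).$$

Let $\theta(G)$ be the number of $\tau$ with $G(\tau)=G$. Then

$$L(P)\lesssim\sum_G\theta(G)\,u(G). \tag{7}$$

We have four estimates:

$$\sum_G\theta(G)\le N^{k-1},\qquad \theta(G)\lesssim L(G),\qquad \sum_G u(G)\le N^2,\qquad u(G)\le U(G).$$

The first counts the sets $\tau$, and the second follows from (3). The third holds because $u(G)\le u(G)^2$ and $\sum_G u(G)^2\le N^2$. The fourth holds because $u(G)$ is at most the number of facets containing $G$.

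Now bound the terms of (7).

- Faces with $U(G)<M$ contribute at most $MN^{k-1}$.
- Faces with $L(G)<M$ contribute $O(MN^2)$, which is $O(N^{k-1})$ because $k\ge3$.
- All other faces are splitting. They contribute $O(N^{k-1})$ by Proposition 7.

Hence $L(P)\lesssim N^{k-1}$. ∎

## 4. Proof of Theorem 2

We descend from $P$ to $\emptyset$ one facet at a time. Each step has at most $m$ choices, and a step with many choices must on average discard many vertices. Because vertices may concentrate in subspaces, we track a sequence of vertex counts.

### 4.1 A weighted upper bound theorem

When vectors carry weights, the weight of a tuple is the product of the weights of its entries. The empty tuple has weight 1.

**Lemma 8.** *Let $V$ be a finite family of vectors spanning a real vector space of dimension $q+1$, with nonnegative weights of total at most $A$. Let $\mathcal H$ be a finite set of linear hyperplanes, each having all of $V$ on one closed side. Let $\omega(H)$ be the total weight of the ordered $q$-tuples from $V$ that are bases of $H$. Then*

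$$\sum_{H\in\mathcal H}\sqrt{\omega(H)}\le 2^{q/2}(1+A+\dots+A^q).$$

*Proof.* Let $o$ be the sum of the vectors in $V$. For $H\in\mathcal H$, let $f_H$ be the linear functional with kernel $H$ that is nonnegative on $V$ and has $f_H(o)=1$. Choose a vector $c$ for which the numbers $f_H(c)$ are distinct.

Consider a tuple from $V$ that lies in at least one member of $\mathcal H$. Among the members containing it, call the one with the smallest $f_H(c)$ its *minimizer*, and the one with the largest its *maximizer*.

Let $\alpha(H)$ be the total weight of the tuples of length at most $q$ with minimizer $H$. Define $\beta(H)$ in the same way with maximizers. Both $\sum_H\alpha(H)$ and $\sum_H\beta(H)$ are at most $1+A+\dots+A^q$.

Let $(v_1,\dots,v_q)$ be a basis of $H$ taken from $V$. Write $c=f_H(c)\,o+\sum_i\mu_iv_i$ and put $S=\{i:\mu_i<0\}$. For every $H'\in\mathcal H$,

$$f_{H'}(c)-f_H(c)=\sum_i\mu_i f_{H'}(v_i).$$

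This is nonnegative if $H'$ contains $(v_i)_{i\in S}$, and nonpositive if $H'$ contains $(v_i)_{i\notin S}$. So $H$ is the minimizer of the first tuple and the maximizer of the second.

The two tuples and the set $S$ determine the basis. Hence $\omega(H)\le2^q\alpha(H)\beta(H)$, and Cauchy–Schwarz finishes the proof. ∎

### 4.2 Profiles

Let $G$ be a face of rank $r$. For $1\le j\le r$, let $\nu_j(G)$ be the least number of vertices of $G$ lying outside a $(j-1)$-dimensional linear subspace of $\operatorname{span}G$. Thus

$$f_0(G)=\nu_1(G)\ge\dots\ge\nu_r(G)\ge1.$$

For $K\ge1$, a *$K$-profile* of $G$ is a sequence of reals $x_1\ge\dots\ge x_r\ge1$ with $\nu_j(G)\le Kx_j$ for all $j$. The empty face has the empty profile.

**Lemma 9.** *Let $x$ be a $K$-profile of a face $G$ of rank $r\ge1$. To each facet $F$ of $G$ one can assign an index $p=p(F)\in\{1,\dots,r\}$ and an $rK$-profile $x'$ of $F$ such that*

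$$x'_j=x_j\quad(j<p),\qquad x'_j\le x_{j+1}\quad(p\le j\le r-1), \tag{8}$$

*and such that the numbers*

$$z(F)=\prod_{j=p}^{r-1}\left(\frac{x'_j}{x_{j+1}}\right)^{1/2}$$

*satisfy $\sum_F z(F)\le C(r,K)$. For $r=1$, the only facet is $\emptyset$.*

*Proof.* **An adapted chain of subspaces.** For $0\le j\le r-1$, let $R_j$ be a $j$-dimensional subspace attaining $\nu_{j+1}(G)$. Put $I_j=R_j\cap\dots\cap R_{r-1}$. These subspaces increase with $j$, and $\dim I_j\le j$. At most $r\nu_{j+1}(G)$ vertices of $G$ lie outside $I_j$.

Starting from $W_r=\operatorname{span}G$ and working downwards, choose $j$-dimensional subspaces $W_j$ with $I_j\subseteq W_j\subset W_{j+1}$. Then

$$\#\{\text{vertices of } G\text{ outside } W_{j-1}\}\le rKx_j\qquad(1\le j\le r). \tag{9}$$

**The new profile.** For a facet $F$ of $G$, put $H=\operatorname{span}F$, and let $p$ be the least index with $W_p\not\subseteq H$. Then $\dim(W_j\cap H)=j-1$ for all $j\ge p$. Define

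$$x'_j=x_j\quad(j<p),\qquad x'_j=\min\{x_{j+1},\nu_j(F)\}\quad(p\le j\le r-1).$$

This sequence is nonincreasing, its entries are at least 1, and it satisfies (8).

For $j<p$, the subspace $W_{j-1}\subseteq H$ and (9) show that $\nu_j(F)\le rKx_j$. For $j\ge p$, the subspace $W_j\cap H$ shows that $\nu_j(F)\le rKx_{j+1}$. So $x'$ is an $rK$-profile of $F$.

**The sum.** The *level* of a vertex $v$ of $G$ is the least $l$ with $v\in W_l$. Give a vertex of level $l$ the weight $1/x_l$. By (9), the total weight is at most $r^2K$.

Fix $p$ and a facet $F$ with $p(F)=p$. Consider the tuples $(v_p,\dots,v_{r-1})$ of vertices of $F$ that form a basis of $H/W_{p-1}$. Choosing the entries one at a time shows that there are at least $\prod_{j=p}^{r-1}\nu_j(F)$ of them.

To bound the weight of such a tuple, reorder it so that its levels satisfy $l_p\le\dots\le l_{r-1}$. All these levels are at least $p$. The subspace $W_{p-1}$ and the vectors $v_p,\dots,v_j$ span a $j$-dimensional subspace of $W_{l_j}\cap H$, which has dimension $l_j-1$. Hence $l_j\ge j+1$, and the tuple has weight at least $\prod_{j=p}^{r-1}1/x_{j+1}$.

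The total weight of these tuples is therefore at least $z(F)^2$. Apply Lemma 8 in $\operatorname{span}(G)/W_{p-1}$, to the images of the vertices of $G$ and the hyperplanes $H/W_{p-1}$. It bounds the sum of $z(F)$ over the facets with $p(F)=p$ in terms of $r$ and $K$. Summing over $p$ proves the lemma. ∎

### 4.3 Counting flags

Start from the 1-profile $x^{d+1}=(n,\dots,n)$ of $P$. Apply Lemma 9 repeatedly along every flag

$$P=G_{d+1}\supset G_d\supset\dots\supset G_0=\emptyset.$$

Step $r$ passes from $G_r$ to $G_{r-1}$. It produces an index $p_r$, a profile $x^{r-1}$ and a number $z_r$, which depend only on $G_{d+1},\dots,G_{r-1}$. The constants $K$ never exceed $(d+1)!$.

**An upper bound for weighted sums.** Every face of $P$ has at most $m$ facets. So for fixed $G_{d+1},\dots,G_r$ and $0\le\lambda\le1$, Lemma 9 and Hölder's inequality give

$$\sum_{G_{r-1}}z_r^{\lambda}\lesssim m^{1-\lambda}.$$

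Sum first over $G_0$, then over $G_1$, and so on. For any fixed $\lambda_1,\dots,\lambda_{d+1}\in[0,1]$, this yields

$$\sum_{\text{flags}}\ \prod_r z_r^{\lambda_r}\lesssim m^{\sum_r(1-\lambda_r)}. \tag{10}$$

**An identity for each flag.** Fix a flag. By (8), step $r$ deletes entry $p_r$ of the profile and may lower the later entries. Let $\ell_r=\log x^r_{p_r}$ be the logarithm of the deleted entry. For $0\le y<\log n$, put

$$\delta_r(y)=\#\{j:\ p_r\le j\le r-1,\ \ \log x^{r-1}_j\le y<\log x^r_{j+1}\}.$$

This counts the entries whose logarithm is lowered past $y$ in step $r$. We have

$$\int_0^{\log n}\delta_r(y)\,dy=-2\log z_r,\qquad\text{and}\qquad \delta_r(y)=0\ \text{ unless }\ \ell_r>y. \tag{11}$$

Initially $d+1$ entries have logarithm greater than $y$, and at the end there are none. Each of them is either deleted while above $y$ or lowered past $y$. Writing $q(y)=\#\{r:\ell_r>y\}$, we obtain

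$$\sum_r\delta_r(y)=d+1-q(y). \tag{12}$$

**Choosing the exponents.** List the steps in nonincreasing order of $\ell_r$, breaking ties by index. Give them the labels $d,d-1,\dots,0$ in this order, and let $s(r)$ be the label of step $r$. There are $(d+1)!$ possible labelings, so it suffices to count the flags with one given labeling $s$. Put

$$\lambda_r=\min\{1,\ t/s(r)\},$$

with $\lambda_r=1$ when $s(r)=0$.

We claim that every flag with labeling $s$ satisfies

$$\sum_r\lambda_r\delta_r(y)\le t\qquad(0\le y<\log n).$$

If $q(y)=d+1$, the sum is zero by (12). Otherwise, (11) shows that only steps with $\ell_r>y$ contribute. These are the first $q(y)$ steps in the list, so they have $s(r)\ge d+1-q(y)$. Thus $\lambda_r\le t/(d+1-q(y))$ for each of them, and (12) proves the claim.

Integrating the claim and using (11) gives

$$\prod_r z_r^{\lambda_r}\ge n^{-t/2}$$

for every flag with labeling $s$. By (10), the number of such flags is

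$$\lesssim n^{t/2}\,m^{\sum_r(1-\lambda_r)}=n^{t/2}\,m^{\sum_{j=1}^d\max(0,\,1-t/j)}.$$

This is the first assertion of Theorem 2.

**The case $n=m=N$.** Put $D=d+1$ and $t=De^{-1/2}$. The function $\max(0,1-t/j)$ is nondecreasing in $j$, so the exponent of $N$ is at most

$$\frac t2+\int_t^{D}\Big(1-\frac t\xi\Big)\,d\xi=\frac t2+D-t-t\log\frac Dt=(1-e^{-1/2})D.$$

This is less than $\lfloor d/2\rfloor$ for $d=6$ and for every $d\ge8$. For $d=7$, the choice $t=5$ gives the exponent

$$\frac52+\frac16+\frac27=\frac{62}{21}<3.$$

This completes the proof of Theorem 2. ∎

## 5. What remains open

The order of $\Phi_d(N)$ is now known for $d\le3$ and for $d=5,6,8$. This paper does not determine it in the other dimensions. For large $d$, the exponent lies between $\lfloor(d+1)/3\rfloor$ and $0.3935\,(d+1)$. Theorem 1 supports the conjecture that $\Phi_d(N)=O(N^{(d+1)/3})$ for all $d$, which would be sharp whenever $3$ divides $d+1$.

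The gap at $d=7$ is tied to the fatness problem. Joining a 4-polytope with an $N$-gon gives $\Phi_7(2N)\ge N\,\Phi_4(N)$. So a proof that $\Phi_7(N)=O(N^2)$ would show that 4-polytopes have bounded fatness.
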